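\documentclass[11pt,a4paper]{article}
\usepackage[a4paper,hmargin=2.8cm,vmargin=3cm]{geometry}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prp}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\numberwithin{equation}{section}

\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\eps}{\varepsilon}
\newcommand{\detP}{{\det}_P\,}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title{Ballistic Motion and Localization Lengths\\ for Arbitrary Weak Potentials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A quantum particle in a weak random potential of size $\lambda$ keeps its velocity up to times of order $\lambda^{-2}$. This forces eigenfunctions to spread over distances of the same order. The known proofs rely on the randomness of the potential. We show that no randomness is needed. For the Schr\"odinger operator on $\bZ^d$, in any dimension and with an arbitrary potential of mean square $\lambda^2$, the motion averaged over the initial site is ballistic up to times of order $\lambda^{-2}$, and most eigenfunctions have localization length at least of order $\lambda^{-2}$. The bounds have no logarithmic corrections, and the power of $\lambda$ is optimal. They follow from a sharp sum rule for the number of particle-hole pairs which the potential creates out of a Fermi sea.
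\end{abstract}

\section{Introduction}

The motion of a quantum particle in a weak random environment has been studied for a long time, and it is by now well understood on the kinetic time scale. The standard model, due to Anderson \cite{A}, is the operator
\begin{equation}\label{eq:H}
H = H_0 + V, \qquad (H_0\psi)(x) = \sum_{|y-x|=1}\psi(y),
\end{equation}
on $\ell^2(\bZ^d)$, where the $V(x)$ are independent and identically distributed, with mean zero and small variance $\lambda^2$. Fermi's golden rule predicts that the particle is scattered at a rate of order $\lambda^2$. Up to the kinetic time $\lambda^{-2}$ it should move on straight lines. Eigenfunctions, whether or not they are localized, should then extend at least over the mean free path, which is also of order $\lambda^{-2}$.

\medskip

These predictions have been confirmed. In one dimension, for bounded random variables, the Lyapunov exponent at an energy $0<|E|<2$ satisfies
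\begin{equation}\label{eq:PF}
\gamma(E) = \frac{\lambda^2}{2(4-E^2)} + O(\lambda^3);
\end{equation}
see \cite{PF}. The linear Boltzmann equation on the kinetic scale was derived in the continuum in \cite{Sp,EY}, and on $\bZ^3$ in \cite{C}. Schlag, Shubin and Wolff \cite{SSW} proved that in two dimensions most eigenfunctions have localization length at least $\lambda^{-2+\eps}$. Chen \cite{C} obtained the bound $\lambda^{-2}/|\log\lambda|$ in three dimensions. For independent potentials one can even go beyond the kinetic scale: diffusion up to times $\lambda^{-2-\kappa}$ was established in \cite{ESY} for $d=3$, and in \cite{BDH} for Gaussian potentials and $d\geq 2$. All these proofs use the independence, or the Gaussian structure, of the potential in an essential way.

\medskip

The situation is different for potentials which are deterministic or strongly correlated. In one dimension, trace formulas like those of \cite{DK,KS} bound averages of transmission coefficients in terms of $\sum_x V(x)^2$, whatever the potential. Multidimensional trace inequalities of this kind have been used to study the absolutely continuous spectrum for decaying potentials; see \cite{LNS}. For a general non-decaying potential of size $\lambda$ in $d\geq2$, however, we are not aware of any lower bound for the mean free path beyond the order $\lambda^{-1}$ given by Duhamel's formula. This leaves a basic question open. Is the length $\lambda^{-2}$ a consequence of randomness, or is it a lower bound for every potential? Could a carefully designed potential localize most states on a much shorter scale?

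\medskip

Let us first discuss this question heuristically. Let $v_j$ be the components of the velocity operator, and let $e(p)=2\sum_j\cos p_j$ be the symbol of $H_0$. For $V\in\ell^2(\bZ^d)$, the lowest order of perturbation theory gives
\[
\sum_{j=1}^d \big\|[v_j,e^{-itH}]\big\|_{\HS}^2 \simeq \int \frac{dp\,dq}{(2\pi)^{2d}}\, |\widehat V(p-q)|^2\, |\nabla e(p)-\nabla e(q)|^2\, \frac{4\sin^2\big(t(e(p)-e(q))/2\big)}{(e(p)-e(q))^2}.
\]
At fixed $p-q$, the gradient of $e(p)-e(q)$ is exactly the change of the velocity. The integral over $p$ is therefore of order $|t|$, and Plancherel's theorem bounds the whole expression by a multiple of $|t|\sum_x V(x)^2$. At this order, the average over the initial state does the job of the average over the disorder.

The difficulty lies in the higher orders. Consider $V(x)=\lambda(-1)^{x_1}$. The plane waves with $|\cos p_1|\lesssim\lambda$ are reflected already after a time of order $\lambda^{-1}$, and perturbation theory breaks down for them. In this example they form a fraction of order $\lambda$ of all states, so they do no harm. A general potential can have many such resonances. One has to rule out that the amplitudes which they produce at different times add up coherently.

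\medskip

Our main result, Theorem \ref{thm:main}, states that the lowest order gives the correct upper bound. There is an absolute constant $K$ such that
\begin{equation}\label{eq:intro}
\sum_{j=1}^d \big\|[v_j,e^{-itH}]\big\|_{\HS}^2 \leq K d\, |t| \sum_{x\in\bZ^d} V(x)^2
\end{equation}
for every potential, every dimension and every time. It follows that the motion in any potential of mean square $\lambda^2$ is ballistic, on average over the initial site, as long as $\lambda^2|t|$ is small. In Theorem \ref{thm:eig} we deduce that most eigenfunctions in a large box have only a small part of their mass in any slab of thickness much smaller than $\lambda^{-2}$. This extends the lower bounds on localization lengths of \cite{SSW,C} to arbitrary potentials in all dimensions, and it removes the losses $\lambda^\eps$ and $|\log\lambda|$. It does not improve on \cite{ESY,BDH} for the potentials treated there. No statement about all potentials could do so, because of \eqref{eq:PF}.

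\medskip

The proof of \eqref{eq:intro} uses no expansion. We fill all states whose velocity exceeds a given level, and we continue the survival amplitude of this Fermi sea analytically in a constant vector potential. Several ideas behind this argument come from earlier work. Bounding a logarithmic average from below by one explicit value of a subharmonic function is Herman's method \cite{He}, and Jensen-type formulas underlie the sum rules of \cite{DK,KS,LNS}. Complex vector potentials were used to probe localization lengths by Hatano and Nelson \cite{HN}. Analyticity in a complex boost also appears in the inverse scattering theory of the one-dimensional time-dependent Schr\"odinger equation \cite{M}. The right-hand side of our sum rule is the energy shift of a Fermi sea, a quantity studied in \cite{FLLS}, and its integral over the Fermi level is a simple case of Koplienko's trace formula \cite{K}. The new point is the choice of the analytic family. Every member on the boundary is gauge equivalent to a multiple of $H$, while the potential drops out at the center.

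\section{Fermi seas and particle-hole excitations}\label{sec:fock}

We need second quantization only in finite dimensions. The fermionic Fock space over $\bC^n$ is $\bigoplus_{k=0}^n\bigwedge^k\bC^n$. For an $n\times n$ matrix $Y$, the operator $d\Gamma(Y)$ acts on $\bigwedge^k\bC^n$ as the sum of $Y$ over the $k$ factors, so that $e^{d\Gamma(Y)}=\bigwedge^k e^Y$ on this space. If $Y$ is Hermitian, the eigenvalues of $d\Gamma(Y)$ are the sums over subsets of the eigenvalues of $Y$. The largest one is $\tr Y_+$, where $y_+=\max(y,0)$.

\medskip

Let $P$ be an orthogonal projection, and let $f_1,\dots,f_k$ be an orthonormal basis of its range. The associated Fermi sea is the Slater determinant $\Omega_P=f_1\wedge\dots\wedge f_k$. We write $\detP M=\det(\langle f_i,Mf_j\rangle)_{i,j\leq k}$, with the value $1$ if $P=0$. Then
\begin{equation}\label{eq:overlap}
\langle\Omega_P,e^{d\Gamma(Y)}\Omega_P\rangle=\detP e^Y .
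\end{equation}
When each particle of the Fermi sea is evolved by a unitary matrix $U$, the expected number of particles outside the range of $P$ is
\[
\cN_P(U)=\|(1-P)UP\|_{\HS}^2 .
\]
We call $\cN_P(U)$ the number of particle-hole excitations.

\medskip

Next, we fix the notation on the lattice. Let $X_j$ be the multiplication by $x_j$, and let $(S_j\psi)(x)=\psi(x-e_j)$. The $S_j$ are commuting unitaries, and
\[
H_0=\sum_{j=1}^d(S_j+S_j^*),\qquad v_j=i[H,X_j]=i(S_j^*-S_j).
\]
In particular $\|v_j\|=2$, and $\|v_j\delta_x\|^2=2$ for all $x$. Potentials are always real. They may be unbounded, in which case $H$ is self-adjoint on the domain of $V$. We write $v_j(t)=e^{itH}v_je^{-itH}$ and $\Lambda_L=\{-L,\dots,L\}^d$. The mean square displacement, averaged over initial sites in $\Lambda_L$, is
\[
r_L(t)^2=\frac1{|\Lambda_L|}\sum_{x\in\Lambda_L}\sum_{y\in\bZ^d}|y-x|^2\,|\langle\delta_y,e^{-itH}\delta_x\rangle|^2 .
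\]
For $V=0$ it equals $2dt^2$. We can now state our main result.

\begin{thm}\label{thm:main}
Let $d\geq1$ and $K=1400$. For every $V\in\ell^2(\bZ^d)$ and all $t\in\bR$,
\begin{equation}\label{eq:main}
\sum_{j=1}^d\big\|[v_j,e^{-itH}]\big\|_{\HS}^2\leq Kd\,|t|\,\|V\|_2^2 .
\end{equation}
More generally, let $V:\bZ^d\to\bR$ be any potential with
\[
\lambda^2:=\limsup_{L\to\infty}\frac1{|\Lambda_L|}\sum_{x\in\Lambda_L}V(x)^2<\infty .
\]
Then, for all $t\in\bR$,
\begin{equation}\label{eq:vel}
\limsup_{L\to\infty}\frac1{|\Lambda_L|}\sum_{x\in\Lambda_L}\sum_{j=1}^d\big\|(v_j(t)-v_j)\delta_x\big\|^2\leq Kd\,\lambda^2|t|
\end{equation}
and
\begin{equation}\label{eq:ball}
\limsup_{L\to\infty}\Big|\,r_L(t)-\sqrt{2d}\,|t|\,\Big|\leq\sqrt{Kd}\;\lambda\,|t|^{3/2}.
\end{equation}
\end{thm}

{\it Remarks.}
\begin{itemize}
\item Adding a constant to $V$ changes nothing, so $\lambda$ can be replaced by the standard deviation of $V$. For a stationary random potential with variance $\lambda^2$, the same proof gives \eqref{eq:vel} and \eqref{eq:ball} with expectations in place of spatial averages. This covers arbitrary correlations and all distributions with two moments, as well as quasi-periodic and skew-shift potentials.
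\item The time scale $\lambda^{-2}$ is optimal. For the Gaussian Anderson model on $\bZ^3$, the velocity distribution relaxes on this scale, according to the Boltzmann equation derived in \cite{C}. We did not optimize $K$. The constant in the underlying sum rule, Theorem \ref{thm:sum}, is optimal.
\item An average over initial states is necessary, as the staggered potential in the introduction shows. For fermions it is supplied by the Pauli principle. If $0\leq\gamma\leq1_{\Lambda_L}$ is a one-particle density, then $|\tr\gamma(v_j(t)-v_j)|\leq|\Lambda_L|^{1/2}\|(v_j(t)-v_j)1_{\Lambda_L}\|_{\HS}$. By \eqref{eq:vel}, no state of the ideal Fermi gas changes its current per site by more than $\lambda\sqrt{Kd|t|}$ in the limit $L\to\infty$.
\item The theorem says nothing about the spectral type of $H$. Its proof uses that $V$ is independent of time and that the hopping is between nearest neighbours. A version of \eqref{eq:main} in the continuum is proved in Appendix \ref{app:cont}.
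\end{itemize}

\medskip

Theorem \ref{thm:main} also controls eigenfunctions. Let $\Lambda=\{1,\dots,L\}^d$, and let $H_\Lambda=1_\Lambda H1_\Lambda$, acting on $\ell^2(\Lambda)$. For a unit vector $\psi$, we denote by
\[
m_\ell(\psi)=\sup_{a\in\bR}\ \sum_{x:\ a\leq x_1\leq a+\ell}|\psi(x)|^2
\]
its largest mass in a slab of thickness $\ell$. This is also an upper bound for its mass in any cube of side $\ell$.

\begin{thm}\label{thm:eig}
Let $d\geq1$. There is a constant $C$, depending only on $d$, with the following property. Let $V:\Lambda\to\bR$ be arbitrary, and set
\[
\lambda^2=\frac1{L^d}\sum_{x\in\Lambda}V(x)^2,\qquad\mu=\lambda^2+\frac1L .
\]
Then, for every orthonormal basis $\{\psi_n\}$ of eigenfunctions of $H_\Lambda$ and every $\ell\geq\max(1,\mu^{-1/2})$,
\begin{equation}\label{eq:eig}
\frac1{L^d}\sum_n m_\ell(\psi_n)^2\leq C(\mu\ell)^{1/5}.
\end{equation}
\end{thm}

{\it Remark.} By Markov's inequality, for every $\delta>0$ there is $c>0$ such that the following holds for small $\lambda$ and $L\geq\lambda^{-2}$. All but a fraction $\delta$ of the eigenfunctions have mass at most $\delta$ in every slab of thickness $c\lambda^{-2}$. The scale $\lambda^{-2}$ is the right one in every dimension: sums $V_1(x_1)+\dots+V_d(x_d)$ of one-dimensional Anderson potentials have product eigenfunctions, which decay in each direction at the rate \eqref{eq:PF}. We do not expect the exponent $1/5$ to be optimal.

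\medskip

Both theorems are based on one observation. If the velocity changes, then particles must cross the surfaces on which a component of the velocity has a given value $c$. The number of crossings is the number of excitations of the Fermi sea bounded by this surface. In Section \ref{sec:exc} we estimate this number, averaged over $c$ and over an angle $\theta$. In Section \ref{sec:proof} we interpret $\theta$ as a constant vector potential and remove it by a gauge transformation.

\section{Bounds on the number of excitations}\label{sec:exc}

Throughout this section, all operators are $n\times n$ matrices, and the estimates do not depend on $n$. We write $\Re Y=(Y+Y^*)/2$. We begin with three elementary bounds.

\begin{lem}\label{lm:basic}
Let $P$ be an orthogonal projection. For every matrix $Y$,
\begin{equation}\label{eq:growth}
|\detP e^Y|\leq\exp\big(\tr(\Re Y)_+\big).
\end{equation}
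For Hermitian $Y_1,Y_2$,
\begin{equation}\label{eq:subadd}
\tr(Y_1+Y_2)_+\leq\tr(Y_1)_++\tr(Y_2)_+ .
\end{equation}
For unitary $U$,
\begin{equation}\label{eq:logdet}
\cN_P(U)\leq-2\log|\detP U| .
\end{equation}
\end{lem}

\begin{proof}
The largest eigenvalue of $\Re d\Gamma(Y)=d\Gamma(\Re Y)$ is $\tr(\Re Y)_+$. Hence
\[
\frac d{ds}\|e^{s\,d\Gamma(Y)}\Omega_P\|^2\leq2\tr(\Re Y)_+\,\|e^{s\,d\Gamma(Y)}\Omega_P\|^2,
\]
and \eqref{eq:growth} follows from \eqref{eq:overlap}. Eq.~\eqref{eq:subadd} is the subadditivity of the largest eigenvalue, applied to $d\Gamma(Y_1)+d\Gamma(Y_2)$. Finally, let $s_1,\dots,s_k\in[0,1]$ be the singular values of $PUP$ on the range of $P$. Then
\[
\cN_P(U)=\tr P-\|PUP\|_{\HS}^2=\sum_i(1-s_i^2)\leq-\sum_i\log s_i^2,
\]
which is \eqref{eq:logdet}.
\end{proof}

Let $B$ be Hermitian, with an orthonormal eigenbasis $\{u_a\}$ and eigenvalues $\beta_a$. We measure the change of $B$ under a unitary $U$ by
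\[
\Delta_B(U)=\sum_{a,b}|\langle u_a,Uu_b\rangle|^2\,|\beta_a-\beta_b| .
\]
Since $\|[B,U]\|_{\HS}^2$ is the same sum with $|\beta_a-\beta_b|^2$, we have
\begin{equation}\label{eq:comm}
\|[B,U]\|_{\HS}^2\leq\Big(\max_{a,b}|\beta_a-\beta_b|\Big)\,\Delta_B(U).
\end{equation}
The goal of this section is the following sum rule.

\begin{thm}\label{thm:sum}
Let $A,B,V$ be Hermitian, with $[A,B]=0$. For $T>0$ and $\cos\theta\neq0$, let
\begin{equation}\label{eq:Utheta}
U_\theta=\exp\Big(-iT\Big[A+B\tan\theta+\frac V{\cos\theta}\Big]\Big).
\end{equation}
Then
\begin{equation}\label{eq:sum}
\int_{-\pi}^\pi\frac{d\theta}{2\pi}\,\Delta_B(U_\theta)\leq2T\tr V^2 .
\end{equation}
\end{thm}

{\it Remark.} The right-hand side is exactly the value given by the golden rule. Choose the $u_a$ to be also eigenvectors of $A$, with eigenvalues $\alpha_a$, and suppose that $V_{ab}=\langle u_a,Vu_b\rangle$ vanishes whenever $\beta_a=\beta_b$. Replace $V$ by $\eps V$, divide by $\eps^2$ and let $\eps\to0$. With $z=\tan\theta$, Fatou's lemma and Plancherel's theorem show that the lower limit of the left-hand side is at least
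\[
\sum_{a,b}|V_{ab}|^2|\beta_a-\beta_b|\int_\bR\frac{dz}\pi\,\Big|\int_0^Te^{is(\alpha_a-\alpha_b+z(\beta_a-\beta_b))}ds\Big|^2=2T\tr V^2 .
\]
So the constant $2$ is optimal.

\medskip

To prove Theorem \ref{thm:sum}, we first work at a fixed Fermi level $c\in\bR$. We set $P_c={\bf1}(B>c)$ and
\[
\cE(c)=\tr(B-c+V)_++\tr(B-c-V)_+-2\tr(B-c)_+ .
\]

\begin{prp}\label{prop:fixed}
Under the assumptions of Theorem \ref{thm:sum}, we have, for every $c\in\bR$,
\[
\int_{-\pi}^\pi\frac{d\theta}{2\pi}\,\cN_{P_c}(U_\theta)\leq T\,\cE(c).
\]
\end{prp}

\begin{proof}
Let $P=P_c$. For $|w|\leq1$ with $w\neq\pm i$, let $\zeta=(1+iw)/(1-iw)$. Both $\zeta$ and $\zeta^{-1}$ have positive real part for $|w|<1$, and they are purely imaginary for $|w|=1$. We define
\[
Y(w)=-iTA+\frac T2\,\zeta\,(B-c-V)+\frac T2\,\zeta^{-1}(B-c+V)
\]
and, with $m_\pm=\tr(B-c\pm V)_+$,
\[
F(w)=\exp\Big(-\frac T2\big(\zeta m_-+\zeta^{-1}m_+\big)\Big)\,\detP e^{Y(w)} .
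\]
The function $F$ is analytic in the open unit disc, and continuous up to the boundary except possibly at $\pm i$. We consider it in the interior, on the boundary, and at the center.

In the interior, we have
\[
\Re Y(w)=\frac T2(\Re\zeta)(B-c-V)+\frac T2(\Re\zeta^{-1})(B-c+V).
\]
Since the two coefficients are positive, \eqref{eq:growth} and \eqref{eq:subadd} imply that $|F(w)|\leq1$.

On the boundary, for $w=e^{i\theta}$, we compute
\[
\frac{\zeta+\zeta^{-1}}2=\frac{1-w^2}{1+w^2}=-i\tan\theta,\qquad\frac{\zeta-\zeta^{-1}}2=\frac{2iw}{1+w^2}=\frac i{\cos\theta}.
\]
Hence $e^{Y(w)}=e^{iTc\tan\theta}\,U_\theta$, and $|F(e^{i\theta})|=|\detP U_\theta|$.

At the center, $\zeta=1$ and the potential cancels: $Y(0)=-iTA+T(B-c)$. The matrices $A$, $B$ and $P$ commute, so $|\detP e^{Y(0)}|=\exp(T\tr(B-c)_+)$. Therefore
\[
\log|F(0)|=-\frac T2\,\cE(c).
\]

The function $\log|F|$ is subharmonic, so its mean over each circle $|w|=r<1$ is at least $\log|F(0)|$. Since $-\log|F|\geq0$, Fatou's lemma gives, as $r\to1$,
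\[
\int_{-\pi}^\pi\frac{d\theta}{2\pi}\,\big(-2\log|\detP U_\theta|\big)\leq-2\log|F(0)|=T\,\cE(c).
\]
The claim follows from \eqref{eq:logdet}.
\end{proof}

At a given Fermi level, $\cE(c)$ is not bounded by a universal multiple of $\tr V^2$. After integration over $c$, however, both sides of the last estimate can be computed exactly. This is the content of the next proposition, which we prove in Section \ref{sec:int}.

\begin{prp}\label{prop:int}
For Hermitian $B,V$ and unitary $U$,
\begin{equation}\label{eq:int}
\int_\bR\cN_{P_c}(U)\,dc=\frac12\Delta_B(U)\qquad\text{and}\qquad\int_\bR\cE(c)\,dc=\tr V^2 .
\end{equation}
\end{prp}

\begin{proof}[Proof of Theorem \ref{thm:sum}]
We integrate the bound of Proposition \ref{prop:fixed} over $c$, exchange the two integrals on the left-hand side, whose integrand is non-negative, and apply \eqref{eq:int}.
\end{proof}

\section{Proof of main results}\label{sec:proof}

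We now apply the sum rule to the operator \eqref{eq:H}. For $\sigma\in\{-1,1\}^d$ we use the notation
\[
S=\sum_{j=1}^dS_j^{\sigma_j},\qquad J=i(S^*-S)=\sum_{j=1}^d\sigma_jv_j,\qquad H_\theta=H_0\cos\theta-J\sin\theta+V .
\]
Observe that $H_0=S+S^*$ for every $\sigma$, that $[H_0,J]=0$, and that $\|J\|\leq2d$.

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let first $V\in\ell^2(\bZ^d)$.

\medskip

\emph{Step 1: The sum rule in infinite volume.} We claim that, for all $T>0$,
\begin{equation}\label{eq:s1}
\int_{-\pi}^\pi\frac{d\theta}{2\pi}\,\big\|[J,e^{-iTH_\theta/\cos\theta}]\big\|_{\HS}^2\leq8d\,T\,\|V\|_2^2 .
\end{equation}
Consider the same operators on the box $\Lambda_N$, with periodic boundary conditions and with $V$ restricted to the box. The shifts are still commuting unitaries. So Theorem \ref{thm:sum} applies with $A=H_0$ and $B=-J$, and in this case $U_\theta=e^{-iTH_\theta/\cos\theta}$. The spectrum of $B$ has diameter at most $4d$. By \eqref{eq:comm}, we obtain \eqref{eq:s1} on the periodic box.

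For fixed $x,y\in\bZ^d$ and a fixed power of $H_\theta$, the matrix element between $x$ and $y$ agrees with the one in infinite volume once $N$ is large. Moreover, $\|H_\theta\|\leq2d+\|V\|_2$ uniformly in $N$. For each $\theta$, the matrix elements of the commutator in \eqref{eq:s1} therefore converge as $N\to\infty$. Fatou's lemma proves \eqref{eq:s1}.

\medskip

\emph{Step 2: Gauge transformation.} The unitary $Q=e^{i\theta\sum_j\sigma_jX_j}$ on $\ell^2(\bZ^d)$ satisfies $QSQ^*=e^{i\theta}S$ and commutes with $V$. Hence
\[
QHQ^*=H_\theta,\qquad Q^*JQ=J\cos\theta-H_0\sin\theta .
\]
With $s=T/\cos\theta$, the integrand in \eqref{eq:s1} equals
\[
\big\|\cos\theta\,[J,e^{-isH}]-\sin\theta\,[H_0,e^{-isH}]\big\|_{\HS}^2 .
\]
Both commutators are Hilbert-Schmidt operators, by Duhamel's formula and because $V\in\ell^2$. The angles $\theta$ and $-\theta$ give the same $s$. By the parallelogram law, the mean of the integrand over these two angles is at least $\cos^2\theta\,\|[J,e^{-isH}]\|_{\HS}^2$. Next, we average over $\sigma$. The mixed terms cancel, and the average of $\|[J,e^{-isH}]\|_{\HS}^2$ is
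\[
D(s):=\sum_{j=1}^d\big\|[v_j,e^{-isH}]\big\|_{\HS}^2 .
\]
Taking adjoints shows that $D(-s)=D(s)$. We arrive at
\begin{equation}\label{eq:s2}
\frac2\pi\int_0^{\pi/2}\cos^2\theta\;D(T/\cos\theta)\,d\theta\leq8d\,T\,\|V\|_2^2 .
\end{equation}

\medskip

\emph{Step 3: Proof of \eqref{eq:main}.} We keep only $0\leq\theta\leq\pi/3$ in \eqref{eq:s2}. On this interval, $s=T/\cos\theta$ runs over $[T,2T]$, with $\cos^2\theta\geq1/4$ and $ds/d\theta\leq2\sqrt3\,T$. Thus
\begin{equation}\label{eq:s3}
\int_T^{2T}D(s)\,ds\leq32\sqrt3\,\pi d\,T^2\|V\|_2^2 .
\end{equation}
Writing $e^{-itH}=e^{-i(s+t)H}e^{isH}$ and using the Leibniz rule for commutators, we find $D(t)\leq2D(s+t)+2D(s)$. For $t>0$, we integrate this inequality over $s\in[2t,3t]$ and apply \eqref{eq:s3} with $T=2t$. This gives
\[
t\,D(t)\leq2\int_{2t}^{4t}D(s)\,ds\leq256\sqrt3\,\pi d\,t^2\|V\|_2^2 .
\]
Since $256\sqrt3\,\pi<1400$ and $D$ is even, \eqref{eq:main} follows.

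\medskip

\emph{Step 4: Proof of \eqref{eq:vel}.} Now let $V$ be a general potential. For a family $O=(O_1,\dots,O_d)$ of bounded operators, we define the seminorm
\[
|O|_L^2=\frac1{|\Lambda_L|}\sum_{x\in\Lambda_L}\sum_{j=1}^d\|O_j\delta_x\|^2 .
\]
Fix $r\in\mathbb N$, and let $H^{(r)}=H_0+V1_{\Lambda_{L+r+1}}$. We expand $e^{-itH}$ in the Dyson series with respect to the bounded operator $H_0$, keeping $e^{-itV}$ as the unperturbed evolution. The term of order $n$ has norm at most $(2d|t|)^n/n!$. Its action on $\delta_y$ depends only on the values of $V$ within distance $n$ of $y$. Hence, for $y\in\Lambda_{L+1}$,
\[
\big\|(e^{-itH}-e^{-itH^{(r)}})\delta_y\big\|\leq\eps_r:=2\sum_{n>r}\frac{(2d|t|)^n}{n!}.
\]
For $x\in\Lambda_L$, the vectors $[v_j,e^{-itH}]\delta_x$ and $[v_j,e^{-itH^{(r)}}]\delta_x$ therefore differ by at most $4\eps_r$ in norm. We have $\|(v_j(t)-v_j)\delta_x\|=\|[v_j,e^{-itH}]\delta_x\|$. Applying \eqref{eq:main} to $H^{(r)}$, we obtain
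\[
|v(t)-v|_L\leq\Big(\frac{Kd|t|}{|\Lambda_L|}\sum_{x\in\Lambda_{L+r+1}}V(x)^2\Big)^{1/2}+4\sqrt d\,\eps_r .
\]
Letting $L\to\infty$ and then $r\to\infty$ proves \eqref{eq:vel}.

\medskip

\emph{Step 5: Proof of \eqref{eq:ball}.} The operator $e^{ikX_j}He^{-ikX_j}-H$ is bounded and differentiable in $k$, with derivative $-v_j$ at $k=0$. Differentiating $e^{ikX_j}e^{-itH}e^{-ikX_j}\delta_x$ at $k=0$ by Duhamel's formula, we get
\[
(X_j-x_j)e^{-itH}\delta_x=e^{-itH}\int_0^tv_j(s)\delta_x\,ds .
\]
Thus $r_L(t)=|\int_0^tv(s)\,ds|_L$. Since $|v|_L=\sqrt{2d}$, it follows that
\[
\Big|\,r_L(t)-\sqrt{2d}\,|t|\,\Big|\leq\Big|\int_0^t|v(s)-v|_L\,ds\Big| .
\]
The integrand is bounded by $4\sqrt d$. We may therefore take the upper limit in $L$ under the integral, and \eqref{eq:vel} gives \eqref{eq:ball}.
\end{proof}

We turn to the eigenfunctions.

\begin{proof}[Proof of Theorem \ref{thm:eig}]
We write $X=X_1$ and $v=v_1$. The constants $C$ below depend only on $d$. We extend $V$ and the $\psi_n$ by zero to $\bZ^d$.

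\medskip

\emph{Step 1: The boundary.} Let $W$ be the part of $H_0$ given by the $2dL^{d-1}$ bonds between $\Lambda$ and its complement, and let $H'=H-W$. The $\psi_n$ are eigenvectors of the bounded operator $H'$. Each bond has trace norm $2$, so Duhamel's formula gives
\[
\|e^{-itH}-e^{-itH'}\|_{\HS}^2\leq2\tr|e^{-itH}-e^{-itH'}|\leq8d\,L^{d-1}|t| .
\]
Combining this with \eqref{eq:main} and $\|v\|=2$, we find
\begin{equation}\label{eq:e1}
\big\|[v,e^{-itH'}]\big\|_{\HS}^2\leq C\mu L^d|t| .
\end{equation}

\medskip

\emph{Step 2: Fourier coefficients of the densities.} We claim that, for $0<|k|\leq1/\ell$,
\begin{equation}\label{eq:e2}
\frac1{L^d}\sum_n|\langle\psi_n,e^{ikX}\psi_n\rangle|^2\leq C\big(\mu/|k|\big)^{1/5}.
\end{equation}
This is trivial if $|k|<\mu$, so we assume that $\eps:=(\mu/|k|)^{1/5}\leq1$. The idea is to write $e^{ikX}$ approximately as a commutator with $H'$. We introduce a regularized inverse of the velocity and its time average,
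\[
g=\frac v{v^2+\eps^2},\qquad G=|k|\int_0^{1/|k|}e^{isH'}g\,e^{-isH'}ds .
\]
Both have norm at most $1/(2\eps)$. Since $2g=(v+i\eps)^{-1}+(v-i\eps)^{-1}$, the resolvent identity gives $\|[g,e^{-isH'}]\|_{\HS}\leq\eps^{-2}\|[v,e^{-isH'}]\|_{\HS}$. Moreover, $i[H',G]=|k|(e^{iH'/|k|}g\,e^{-iH'/|k|}-g)$. From \eqref{eq:e1} we conclude that
\begin{equation}\label{eq:e3}
\|G-g\|_{\HS}^2+k^{-2}\|[H',G]\|_{\HS}^2\leq C\eps^{-4}\frac\mu{|k|}L^d=C\eps L^d .
\end{equation}

Next, $e^{-ikX}He^{ikX}-H=v\sin k+(\cos k-1)(S_1+S_1^*)$. As $|k|\leq1$, this implies
\[
[H',e^{ikX}]=e^{ikX}(kv+R)-Z,\qquad\|R\|\leq2k^2,\qquad Z=[W,e^{ikX}] .
\]
The operator $Z$ has at most $4L^{d-1}$ non-zero matrix elements, each of modulus at most $|k|$. Hence $\|Z\|_{\HS}^2\leq4k^2L^{d-1}$. Since $\psi_n$ is an eigenvector of $H'$,
\[
0=\langle\psi_n,[H',e^{ikX}G]\psi_n\rangle=\langle\psi_n,[H',e^{ikX}]G\psi_n\rangle+\langle\psi_n,e^{ikX}[H',G]\psi_n\rangle,
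\]
and therefore
\[
|\langle\psi_n,e^{ikX}vG\psi_n\rangle|\leq\frac{|k|}\eps+\frac{\|Z^*\psi_n\|}{2\eps|k|}+\frac{\|[H',G]\psi_n\|}{|k|}.
\]
We insert $1=(1-vg)+v(g-G)+vG$ and obtain
\[
|\langle\psi_n,e^{ikX}\psi_n\rangle|\leq\|(1-vg)\psi_n\|+2\|(g-G)\psi_n\|+\frac{|k|}\eps+\frac{\|Z^*\psi_n\|}{2\eps|k|}+\frac{\|[H',G]\psi_n\|}{|k|}.
\]
Now we square and sum over $n$. The $\psi_n$ form a basis of $\ell^2(\Lambda)$, and $1-vg$ is a Fourier multiplier, so that
\[
\frac1{L^d}\sum_n\|(1-vg)\psi_n\|^2=\int_{-\pi}^\pi\frac{dp}{2\pi}\Big(\frac{\eps^2}{4\sin^2p+\eps^2}\Big)^2\leq\int_{-\pi}^\pi\frac{dp}{2\pi}\,\frac{\eps^2}{4\sin^2p+\eps^2}=\frac\eps{\sqrt{4+\eps^2}} .
\]
For the other operators we use $\sum_n\|O\psi_n\|^2\leq\|O\|_{\HS}^2$ and \eqref{eq:e3}. The result is
\[
\frac1{L^d}\sum_n|\langle\psi_n,e^{ikX}\psi_n\rangle|^2\leq C\Big(\eps+\frac{k^2}{\eps^2}+\frac1{\eps^2L}\Big).
\]
By assumption, $k^2\leq\ell^{-2}\leq\mu$ and $1/L\leq\mu$. Since $\mu\leq\mu/|k|=\eps^5$, this proves \eqref{eq:e2}.

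\medskip

\emph{Step 3: Proof of \eqref{eq:eig}.} The function
\[
\phi(s)=\ell\int_{|k|\leq1/\ell}(1-\ell|k|)\,e^{iks}\,dk=\Big(\frac{\sin(s/2\ell)}{s/2\ell}\Big)^2
\]
is non-negative, and it is larger than $1/2$ for $|s|\leq\ell$. Hence, for every unit vector $\psi$,
\[
m_\ell(\psi)^2\leq2\sum_{x,y}|\psi(x)|^2|\psi(y)|^2\phi(x_1-y_1)\leq2\ell\int_{|k|\leq1/\ell}|\langle\psi,e^{ikX}\psi\rangle|^2\,dk .
\]
We sum this bound over the $\psi_n$ and apply \eqref{eq:e2}. Since $\ell\int_{|k|\leq1/\ell}(\mu/|k|)^{1/5}dk=\frac52(\mu\ell)^{1/5}$, we obtain \eqref{eq:eig}.
\end{proof}

\section{Integration over the Fermi level}\label{sec:int}

It remains to verify the two identities used at the end of Section \ref{sec:exc}.

\begin{proof}[Proof of Proposition \ref{prop:int}]
Let $\pi_{ab}=|\langle u_a,Uu_b\rangle|^2$. Then $\cN_{P_c}(U)=\sum_{a,b}\pi_{ab}\,{\bf1}(\beta_a\leq c<\beta_b)$, and thus
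\[
\int_\bR\cN_{P_c}(U)\,dc=\sum_{a,b}\pi_{ab}(\beta_b-\beta_a)_+=\frac12\Delta_B(U)+\frac12\sum_{a,b}\pi_{ab}(\beta_b-\beta_a).
\]
The last sum vanishes, because all rows and columns of $(\pi_{ab})$ add up to one. This proves the first identity.

For the second one, let $R\geq\|B\|+\|V\|$. For $c\leq-R$, the three matrices in the definition of $\cE(c)$ are non-negative, so $\cE(c)=0$. For $y\geq-R$ we have $\int_{-R}^\infty(y-c)_+\,dc=(y+R)^2/2$. Applying this to the eigenvalues of $B\pm V$ and of $B$, we find
\[
\int_\bR\cE(c)\,dc=\frac12\tr\Big[(B+R+V)^2+(B+R-V)^2-2(B+R)^2\Big]=\tr V^2 .\qedhere
\]
\end{proof}

\appendix

\section{Schr\"odinger operators in the continuum}\label{app:cont}

In the continuum the velocity is unbounded, and \eqref{eq:main} has to be localized in momentum. We show here that the argument then still works, with balls in momentum space as Fermi seas. We write $p=-i\nabla$.

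\begin{prp}\label{prop:cont}
Let $V\in L^2(\bR^d)\cap L^\infty(\bR^d)$ be real, with $V\geq-1$, and let $H=-\Delta+V$. There is a constant $C$, depending only on $d$, such that for all $t\in\bR$
\[
\int_{|b|\leq1}\big\|[e^{-|p+b|^2},e^{-itH}]\big\|_{\HS}^2\,db\leq C|t|\,\|V\|_2^2 .
\]
\end{prp}

\begin{proof}
We start with Hermitian matrices $A,B,V$ such that $[A,B]=0$, $B\geq0$ and $V\geq-1$. For $T>0$ and $z\in\bR$, let $U_z=e^{-iT(A+z(B+V))}$. Fix $c\in\bR$, and let $P={\bf1}(B<c)$ and $m=\tr(c-B-V)_+$. By \eqref{eq:growth}, the entire function
\[
F(z)=e^{-iTzm}\,\detP e^{-iT(A+z(B+V-c))}
\]
is bounded by one for $\Im z\leq0$. For real $z$, its modulus is $|\detP U_z|$. Since $P$ commutes with $A$, first-order perturbation theory gives, as $\eta\downarrow0$,
\[
\log|F(-i\eta)|=-\eta T\,\widetilde\cE(c)+O(\eta^2),\qquad\widetilde\cE(c)=\tr(c-B-V)_+-\tr P(c-B-V).
\]
For a bounded analytic function in a half-plane, $\log|F|$ is at most the Poisson integral of its boundary values. Therefore
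\[
\frac1\pi\int_\bR\frac{-\log|\detP U_z|}{z^2+\eta^2}\,dz\leq T\,\widetilde\cE(c)+O(\eta).
\]
By monotone convergence and \eqref{eq:logdet}, $\int_\bR z^{-2}\cN_P(U_z)\,dz\leq2\pi T\,\widetilde\cE(c)$.

We integrate this bound against $e^{-c}dc$. On the left-hand side we apply \eqref{eq:int} and \eqref{eq:comm} to the matrix $e^{-B}$, whose spectrum lies in $(0,1]$. On the right-hand side we use the Golden-Thompson inequality, and $e^{-y}-1+y\leq y^2$ for $y\geq-1$, to get
\[
\int_\bR e^{-c}\,\widetilde\cE(c)\,dc=\tr e^{-B-V}-\tr e^{-B}(1-V)\leq\tr e^{-B}V^2 .
\]
This gives
\begin{equation}\label{eq:a1}
\int_\bR\frac{dz}{z^2}\,\big\|[e^{-B},U_z]\big\|_{\HS}^2\leq4\pi T\,\tr e^{-B}V^2 .
\end{equation}

Next, we pass to $L^2(\bR^d)$. Divide $[-n,n]^d$ into cubes $q$ of side $1/n$, with centers $p_q$. Let $\varphi_q$ be the unit vector whose Fourier transform is a positive multiple of $1_q$, and let $\Pi_n$ project onto the span of the $\varphi_q$. For $a\in\bR^d$, we apply \eqref{eq:a1} on this span, with
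\[
A_n\varphi_q=-2a\cdot p_q\,\varphi_q,\qquad B_n\varphi_q=|p_q|^2\varphi_q,\qquad V_n=\Pi_nV\Pi_n .
\]
Since $\|\varphi_q\|_\infty^2\leq(2\pi n)^{-d}$, we have
\[
\tr e^{-B_n}V_n^2\leq(2\pi n)^{-d}\sum_qe^{-|p_q|^2}\|V\|_2^2\longrightarrow(4\pi)^{-d/2}\|V\|_2^2 .
\]
Extend $A_n$ and $B_n$ by zero. The operators $A_n+z(B_n+V_n)$ converge to $zH-2a\cdot p$ on all functions with Fourier transform in $C_c^\infty$. These functions form a core, so the unitary groups converge strongly. Also $e^{-B_n}\Pi_n\to e^{-|p|^2}$ strongly. The Hilbert-Schmidt norm is lower semicontinuous under strong convergence, and so is the integral over $z$, by Fatou's lemma. Finally, $zH-2a\cdot p=z(|p-a/z|^2+V)-|a|^2/z$. Conjugating with $e^{ia\cdot x/z}$, we obtain
\[
\int_1^2\frac{dz}{z^2}\,\big\|[e^{-|p+a/z|^2},e^{-iTzH}]\big\|_{\HS}^2\leq CT\,\|V\|_2^2 .
\]

Let $D(t)$ denote the left-hand side in the proposition. Integrating the last bound over $|a|\leq2$ and substituting $b=a/z$, we find $\int_T^{2T}D(s)\,ds\leq CT^2\|V\|_2^2$. The function $D$ is even and satisfies $D(t)\leq2D(s+t)+2D(s)$. We conclude as in Step 3 of the proof of Theorem \ref{thm:main}.
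\end{proof}

\end{document}
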